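\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\lt}{\ell_{\rm tot}}
\newcommand{\kt}{\kappa_{\rm tot}}

\title{On the sum of the Hodge numbers of elliptically fibered Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every elliptically fibered Calabi-Yau threefold with a rational section satisfies $h_{11}+h_{21}\le 502$. Equality holds only for the Hodge pairs $(11,491)$, $(251,251)$ and $(491,11)$, the three peaks of the Kreuzer-Skarke ``shield.'' The base need not be toric and the Weierstrass model need not be generic. The proof weighs the divisors in the degenerate fibers of a K3 fibration against the moduli that are lost in producing those fibers. It also gives $h_{11}\le491$ and $h_{21}\le491$ without physical assumptions.
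\end{abstract}

\section{Introduction}

The Hodge numbers of the known Calabi-Yau threefolds occupy a bounded region, whose outline is set by the toric hypersurfaces of Kreuzer and Skarke \cite{KS}. In that list the largest value of $h_{11}+h_{21}$ is 502. It is reached at the three points
\begin{equation}
(h_{11},h_{21})=(11,491),\quad(251,251),\quad(491,11).
\label{eq:peaks}
\end{equation}
Much of the structure of the list near these points has been traced to K3 fibrations \cite{CCS}. Elliptically fibered Calabi-Yau threefolds are known to form a bounded class \cite{Gross,FHS}, but those theorems give no numerical limits.

Taylor \cite{Taylor} obtained the bound $h_{21}\le491$ for elliptic threefolds. He also realized each of the pairs \eqref{eq:peaks} by a generic Weierstrass model. Johnson and Taylor \cite{JT} then enumerated the models with $h_{21}\ge350$, and suggested that $h_{11}+h_{21}\le502$ should hold in general. Kim, Vafa and Xu \cite{KVX} derived $h_{11}\le491$ from six-dimensional supergravity. They assume that the classification of superconformal and little string theories is complete, and that tensionless strings appear at every boundary of the tensor branch. By geometric methods, Birkar and Lee \cite{BL} proved that the base has Picard number at most 568; see \cite{Lee} for a review. The separate bounds on the two Hodge numbers add up to 982, and they do not detect the central peak.

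In this paper we prove the inequality suggested in \cite{JT} for elliptic threefolds. Let $X$ be a smooth complex projective threefold with trivial canonical bundle and $h^1(\mathcal O_X)=0$. Suppose that $X$ has an elliptic fibration with a rational section. We show that
\begin{equation}
h_{11}+h_{21}\le502,\qquad h_{11}\le491,\qquad h_{21}\le491,
\label{eq:main}
\end{equation}
and that the first inequality is an equality only for the pairs \eqref{eq:peaks}. The examples in \cite{Taylor} show that all three bounds are sharp. For the associated F-theory models, the first bound says that the number of tensor multiplets, the gauge rank and the number of neutral hypermultiplets add up to at most 501.

We regard $X$ as a family of elliptic K3 surfaces over $\PP^1$. Each degenerate fiber uses up a part $b$ of the anticanonical degree 2 of this $\PP^1$. The constraint $\sum b\le2$ was used in \cite{BL} to limit blow-ups of the base. Here we use it to control divisors and moduli together. We describe the degenerations by a piecewise linear function on an interval, as in work of Alexeev, Brunyate and Engel \cite{ABE} and Odaka \cite{Odaka}; see also \cite{LW}. Those papers allow base change, which alters the Hodge numbers, so the counting has to be done separately.

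Section \ref{sec:Hodge} expresses the Hodge numbers in terms of the K3 fibration. Section \ref{sec:fibers} bounds the number of components of a single fiber. The global estimates and the proof of \eqref{eq:main} are in Section \ref{sec:bounds}, and Section \ref{sec:extensions} lists what remains open.

\section{Hodge structure}
\label{sec:Hodge}

\subsection{The K3 fibration}
\label{sec:K3}

Deformations of $X$ are unobstructed. Small deformations remain elliptic \cite{Kollar-def}, and they keep a rational section because $h^{2,0}=0$. We may therefore take $X$ to be very general in its deformation family. The discrete data introduced below have only countably many possible values, so they are constant on a family of deformations of $X$ of dimension $h_{21}$. By local Torelli, each birational class has only countably many members in this family.

Write the generic fiber of $X\to B$ and the holomorphic three-form as
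\[
y^2=x^3+fx+g,\qquad \Delta=4f^3+27g^2,\qquad \Omega=\eta\wedge dx/y,
\]
where $\eta$ is a rational two-form on $B$. For a curve $C$ on any smooth birational model of $B$, set
\[
A(C)=1+\ord_C\eta-\min\left(\tfrac14\ord_Cf,\tfrac16\ord_Cg\right).
\]
On the minimal regular model over the generic point of $C$, the form $\Omega$ is the N\'eron differential times a two-form of order $\lceil A\rceil-1$. Now $\Omega$ has no poles on any model, and the prime divisors of $X$ are exactly the divisorial valuations on which $\Omega$ has order zero. It follows that $A>0$ always. It also follows that \emph{the prime divisors of $X$ not dominating $B$ are the monodromy orbits of components of the Kodaira fibers over the curves with $A\le1$.}

Every curve on $B$ has $A\le1$. So $f\eta^{-4}$ and $g\eta^{-6}$ are sections of $-4K_B$ and $-6K_B$, and by the negativity lemma they stay regular on the minimal resolution of $B$. The Weierstrass model there has canonical singularities. Its $\mathbb Q$-factorial terminalization differs from $X$ by flops, which preserve smoothness and Hodge numbers \cite{Kollar-flops}. We can thus assume that $B$ is smooth. Since $h^1(\mathcal O_B)=h^2(\mathcal O_B)=0$ and $-12K_B$ is effective, $B$ is rational or an Enriques surface. In the Enriques case $\Delta$ has no zeros and the Hodge numbers are $(11,11)$.

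Suppose $B=\PP^2$. If $(f,g)$ vanish to orders $(4,6)$ at some point, we blow that point up. Otherwise no exceptional curve has $A\le1$, since a surface pair of multiplicity less than one is terminal. Then, as in \cite{GMPSW}, sections and fibral divisors remain independent on the elliptic surface over a general line. That surface has $h^{1,1}=30$, so $h_{11}\le30$. Also $h_{21}\le91+190-9=272$.

In all remaining cases $B$ is ruled. This gives a fibration $X\to\PP^1$ whose generic fiber is an elliptic K3 surface $Y$ over $\CC(t)$. Let $\rho\le20$ be the Picard number of $Y$ over $\CC(t)$, and let $M_p$ be the number of components of the fiber over $p$. Then
\begin{equation}
h_{11}=1+\rho+\sum_p(M_p-1).
\label{eq:h11}
\end{equation}
We call $p$ \emph{marked} if $M_p\ge2$. The zero section of $Y$ has a rational point by Tsen's theorem, so every fiber has a component of multiplicity one.

With $\eta=dt\wedge dz$, the coefficients $f,g$ are binary forms of degrees $8,12$ in the coordinate $z$ on the base of $Y$. For a geometric point $\sigma$ of this base put
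\[
e(\sigma)=\ord_\sigma\Delta,\qquad s(\sigma)=1-\min\left(\tfrac14\ord_\sigma f,\tfrac16\ord_\sigma g\right).
\]
The types $I_k,II,III,IV,I_k^*,IV^*,III^*,II^*$ have $s=1,\frac56,\frac34,\frac23,\frac12,\frac13,\frac14,\frac16$ respectively. We call the roots of $\Delta$ of the last three types \emph{$E$-roots}. By the Shioda-Tate formula \cite{SS}, an elliptic K3 surface has $k\le19$ for $I_k$ and $k\le14$ for $I_k^*$.

Suppose that $Y$ has a fiber $I_k^*$ with $k\ge7$. This fiber is unique. Let $O$ be the zero section, $\Theta_0$ the identity component, $\Theta_1$ the near simple component, and $\Theta_2,\Theta_3,\dots$ the chain of double components. All of these are defined over $\CC(t)$. The divisor
\[
2O+4\Theta_0+3\Theta_1+6\Theta_2+5\Theta_3+4\Theta_4+3\Theta_5+2\Theta_6+\Theta_7
\]
is a $II^*$ fiber of a second elliptic fibration on $Y$, with section $\Theta_8$. This is the change of fibration familiar from heterotic duality \cite{AM}, and it leaves $\rho$ and $M_p$ unchanged. We may therefore assume that
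\begin{equation}
\text{either there is a $II^*$ root, or all additive roots have $e\le12$.}
\label{eq:switch}
\end{equation}

\subsection{Curves over a point}

Fix $p$, let $t$ be a local coordinate there, and take $\eta=dt\wedge dz$. For a Puiseux series $c$ and $r\in\mathbb Q$, the \emph{disc} $u=D(c,r)$ is the valuation
\[
u\Big(\sum a_i(z-c)^i\Big)=\min_i(\ord a_i+ir).
\]
The discs form a tree in which distance is measured by $r$. Let $T_N$ be the subtree of discs with a center in $\CC((t^{1/N}))$. It is the fixed locus of the Galois group over that field. A disc of $T_N$ is \emph{$N$-integral} if $Nr\in\ZZ$. The $N$-integral discs are spaced $1/N$ apart, and they are the only branch points of $T_N$.

Galois orbits of discs correspond to the curves over $p$ on blow-ups of the base. The multiplicity of such a curve in its fiber is the least $N$ for which $u$ is $N$-integral. The curve has $A=Na(u)$, and the $j$-invariant has a pole of order $N\kappa(u)$ along it, where
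\[
a(u)=1+r-\psi(u),\qquad \kappa(u)=u(\Delta)-12\psi(u),\qquad \psi(u)=\min\left(\tfrac14u(f),\tfrac16u(g)\right).
\]

Let $\bar f,\bar g$ be the leading forms at $u$, with a form set to zero if it does not attain the minimum $\psi$. The directions at $u$ are the points of a projective line. In a direction that contains $e$ roots of $\Delta$, the slopes of $a$ and $\kappa$ are
\begin{equation}
s=1-w\quad\text{and}\quad e-12w,\qquad\text{where }w=\min\left(\tfrac14\ord\bar f,\tfrac16\ord\bar g\right).
\label{eq:slopes}
\end{equation}
The sum of $w$ over all directions is at most 2. If $\kappa(u)>0$, then $(\bar f,\bar g)=(-3h^2,2h^3)$ for a quartic $h$, and $w=\frac12\ord h$.

It follows that $a$ is convex and has at most two flat directions at any disc. It tends to infinity at the ends of the tree, because $s(\sigma)>0$. So $a$ takes its minimum $\lambda\in(0,1]$ on a segment $I$, which may be a point. By \eqref{eq:slopes}, $\kappa(u)$ is concave on $I$, with slopes between $-12$ and $12$. We write $\kappa_0,\kappa_1$ for its values at the endpoints and set
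\[
b=1-\lambda,\quad \ell=\text{length of }I,\quad \kappa=\max_I\kappa(u),\quad \cA=\int_I\kappa(u),\quad \hat\ell=\ell+\frac{\kappa_0+\kappa_1}{12}.
\]

The Galois group either fixes $I$ pointwise or \emph{flips} it. If $\ell>0$, the leading forms at an interior point are multiples of the fourth and sixth powers of a quadratic form. At the midpoint, which lies in $T_1$, this form can be taken to be $z$, or $z^2-c$ in the flipped case. So the monomials $z^4$ and $z^6$ occur, and $4\lambda\in\ZZ$ or $6\lambda\in\ZZ$. If also $\kappa>0$, both conditions hold and $2\lambda\in\ZZ$.

We use these definitions at the marked points only. At an unmarked point we let $I$ be the unique 1-integral disc with $a\le1$, and we set $b$, $\ell$ and all values of $\kappa$ to zero. With this convention, for every $p$ and every $u=D(c,r)\in I_p$,
\begin{equation}
u(f)\ge4(r+b),\qquad u(g)\ge6(r+b),\qquad u(\Delta)\ge12(r+b)+\kappa(u).
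\label{eq:conditions}
\end{equation}
Finally we put
\[
m=2-\sum_pb_p,\qquad \lt=\sum_p\ell_p,\qquad \kt=\sum_p\kappa_p.
\]

\subsection{Moduli}

Let $\mu$ be the number of marked points. The deformations of $X$ give at least $h_{21}+4$ parameters in $(f,g)$, modulo changes of the coordinate $z$. The four extra parameters are the automorphisms of the $t$-line and the scale of $\Omega$. They act with finite stabilizer, since no linear algebraic group of positive dimension acts faithfully and birationally on $X$. If we hold the marked points fixed, at least $h_{21}+4-\mu$ parameters remain.

The corresponding first-order variations $(\dot f,\dot g)$ generate a sheaf $\cN$ on $\PP^1$ inside the quotient
\[
\CC(t)^{22}\big/\,\mathfrak{sl}_2(\CC(t))\cdot(f,g).
\]
K3 surfaces of Picard number at least $\rho$ have at most $20-\rho$ moduli. Allowing for the scale, $\cN$ has rank at most $21-\rho$. Put $D=\deg\cN$. Since $\cN$ is globally generated, $h^0(\cN)\le21-\rho+D$. With \eqref{eq:h11} this gives
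\begin{equation}
h_{21}\le17-\rho+\mu+D,\qquad\quad h_{11}+h_{21}\le18+D+\sum_{p\ \rm marked}M_p.
\label{eq:sum}
\end{equation}

\section{Degenerate fibers}
\label{sec:fibers}

We divide the marked fibers into four types:
\[
\text{(a) }\ell=0,\ \kappa=0;\qquad\text{(b) }\ell=0,\ \kappa>0;\qquad\text{(c) }\ell>0,\ \kappa=0;\qquad\text{(d) }\ell>0,\ \kappa>0.
\]
In this section we prove the bounds on $M=M_p$ that are collected in Table \ref{t:local}.

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|l|}
\hline
Type & $\lambda$ & Upper bound on $M$\\
\hline
(a), not special & $\le\frac{13}{14}$ & $242b-10$\\
(a), special & $\frac1{42}$ & $241$\\
(b), (c), (d) & $1$ & $\ell+1+\cA+\kappa$, and also $(\ell+1)\max(1,\kappa)$\\
(b) & $\frac56,\frac34,\frac23$ & $2\kappa+24b+10$\\
(b) & $\frac12,\frac13,\frac14,\frac16$ & $3\kappa+23,\quad\frac{15}2\kappa+45,\quad14\kappa+67,\quad15\kappa+85$\\
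(c) & $\frac56,\frac34,\frac23$ & $3\ell+48b$\\
(c) & $\frac12,\frac13,\frac14,\frac16$ & $6\ell+25,\quad12\ell+47,\quad18\ell+68,\quad30\ell+109$\\
(d) & $\frac12$ & $2\cA+6\ell+4\kappa+29$\\
\hline
\end{tabular}
\caption{\footnotesize Bounds on the number of components of a marked fiber. Special fibers are defined at the end of Section \ref{sec:a}.}
\label{t:local}
\end{table}

\subsection{Counting components}

For an $N$-integral disc $u$, let $\nu(u,N)$ be the number of components of the K3 fiber that lie over $u$ and have multiplicity $N$. Then $M$ is the sum of $\nu$ over all $N$ and all Galois orbits of $N$-integral discs. From now on we write
\[
A=Na(u),\qquad\theta=1-N\lambda,
\]
whether or not $N$ is minimal for $u$. Kodaira's list of fibers and multiplicities shows that $\nu=0$ except in the following cases:
\begin{equation}
\begin{array}{c|cccccccc}
A&\frac16&\frac14&\frac13&\frac12&\frac23&\frac34&\frac56&1\\[2pt]
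\hline
\nu\le&1&2&3&4&3&2&1&\max(1,N\kappa(u))
\end{array}
\label{eq:nu}
\end{equation}
In particular $\theta\ge0$, and discs off $I$ contribute only if $\theta>0$. A direction of slope 1 at an $N$-integral disc contributes nothing for that $N$.

Monodromy improves \eqref{eq:nu}. Choose an edge at $u$, and let $q$ be the denominator of its slope. If the edge lies in $T_1$, so that $a=a_0+sr$ on it, we may instead let $q$ be the common denominator of $a_0$ and $s$. The edge determines a point of the curve $u$. Reading off the leading monomial there and applying Tate's algorithm \cite{Tate} gives three rules.
\begin{itemize}
\item If $q=6$, then $g$ has odd order at this point for types $IV,IV^*$, and order prime to 3 for $I_0^*$. The monodromy is maximal and $\nu\le2$.
\item If $q=4$, then $f$ has odd order for type $I_0^*$, so $\nu\le3$.
\item If $q=2$, then $g/f$ has odd order for type $I_k$, which is therefore non-split. So $\nu\le1+\frac12N\kappa(u)$ when $A=1$. The double components of $I_k^*$ obey the same bound.
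\end{itemize}
When $\kappa(u)=0$ and $A=i/q$, we thus have $\nu\le\nu_q(i)$, where
\[
\nu_6=(1,2,2,2,1,1),\quad\nu_4=(2,3,2,1),\quad\nu_3=(3,3,1),\quad\nu_2=(4,1),\quad\nu_1=(1).
\]
The sums $h_q=\sum_ii\,\nu_q(i)$ are $30,18,12,6,1$.

\subsection{Fibers of type (a)}
\label{sec:a}

Here $I=\{v\}$, and the leading forms at $v$ define a K3 surface with du Val singularities. Choose $z$ so that $v=D(0,r)$ and $a(D(0,0))\le1$. Let $n$ be the denominator of $r$.

We first show that replacing $f,g$ by their leading parts at $v$ cannot decrease $M$. Rescaling $(t,z)$ with weights $(1,r)$ gives a family $\mathcal W$ of Weierstrass models near $t=0$, with parameter $\epsilon$. The members with $\epsilon\ne0$ are isomorphic to the original model, and $W_0$ is defined by the leading parts. The model $W_0$ has the same slopes at $v$, so it has $a\ge\lambda>0$ and is canonical. By inversion of adjunction \cite{KM}, the pair $(\mathcal W,W_0)$ is purely log terminal, so the Gorenstein variety $\mathcal W$ is canonical. In a $\mathbb Q$-factorial terminalization of $\mathcal W$ \cite{BCHM}, the fiber $X_0$ over $\epsilon=0$ is then normal, irreducible and crepant over $W_0$.

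The terminalization contains $M$ prime divisors over $t=0$ that come from the original fiber. Suppose a combination of them restricts to zero on $X_0$. It is then numerically trivial on the nearby fibers over $t=0$, so by Zariski's lemma it is a multiple of $\operatorname{div}(t)$. That multiple must be zero. The $M$ restrictions are therefore independent, and $X_0$ has at least $M$ components over $t=0$.

So let $f,g$ be quasi-homogeneous. Every contributing disc other than $v$ now lies on one of the two \emph{axial} rays from $v$ to $z=0,\infty$, or on a ray from $v$ to another root of $\Delta$. The non-axial rays come in Galois orbits of size $n$, and they contribute only when $n\mid N$. Each ray has a Kodaira type. At distance $d$ along it we have $a=\lambda+sd$. Also $\kappa(u)=kd$ for $I_k$ and $I_k^*$, and we set $k=0$ for the other types.

Fix $N$. On a ray, $A$ increases in steps of $s$. By the rules above, rays of types $II$, $III$, $IV$, $I_k^*$, $IV^*$, $III^*$, $II^*$ contribute at most $2,3,4,5+k,7,8,9$. Each of these is at most $e$. An $I_k$ ray contributes at most $\max(4,e)$, and nothing if $n\mid N$. So each $N<1/\lambda$ contributes at most 28 in all, and $N=1/\lambda$ contributes at most 1.

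If $\frac1{i+1}\le\lambda<\frac1i$, we get $M\le28i+1$. This is at most $242b-10$ for $2\le i\le7$, and also for $i=1$ when $b\ge\frac16$.

If $b<\frac16$, only $N=1$ and $A=1$ occur, and $M\ge2$ forces $b>0$. Each axial ray has at most one contributing disc, at distance $b/s$, with $\nu\le1+kb$. If both contribute, they are adjacent, so $b\ge\frac1{12}$. If one has $\nu\ge2$, then $kb\ge2$ for $I_k$ or $kb\ge1$ for $I_k^*$. In every case $b\ge\frac1{14}$, and $M\le2+24b\le242b-10$.

There remains the range $\lambda<\frac18$, where $242b-10>201$. We sum over $N$ along an axial ray, on which $a=a_0+sr$. Put $d=\gcd(qa_0,qs)$, which is prime to $q$. The value $A=i/q$ occurs only if $d\mid i$. In that case $N<i/(q\lambda)$ runs through a progression of difference $qs/d$. By inspection $\sum_{d\mid i}d\,i\,\nu_q(i)\le h_q$. Apart from the terms in $k$, the ray therefore contributes at most
\[
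\frac{h_q}{q^2s\lambda}+9.
\]
For additive types $2h_q/(q^2s)\le e-k$, and for $s=1$ this quantity is at most 3. The terms in $k$ are estimated using $\sum_N\theta\le1/(2\lambda)$. At $A=1$ we have $\nu\le1+k\theta$ for $I_k^*$. For $I_k$ with $k>0$ we have $\nu\le1+k\theta/2$ if $q=2$, and $\nu\le k\theta$ if $q=1$. Hence an axial ray contributes at most
\begin{equation}
x\max(e,3+e/2)+9,\qquad x=\frac1{2\lambda}>4.
\label{eq:ray}
\end{equation}

Suppose first that $n\lambda\ge\frac14$, so that $n\ge3$. Let $E$ be the sum of $e$ over the non-axial rays. An elliptic K3 surface has at least three singular fibers, so $E\ge n$. If $n\lambda<\frac12$, then $\bar f$ or $\bar g$ vanishes and $E\ge2n$. In both cases $E\ge x$. The disc $v$ contributes at most 8, and the non-axial rays at most $3E/n\le E$. By \eqref{eq:ray},
\[
M\le x\max(27-E,\,18-E/2)+26+E.
\]
The right side decreases with $E$. Setting $E=x$ gives
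\[
M\le\max\left(222-(x-14)^2,\ \tfrac{413}2-\tfrac12(x-19)^2\right)\le232-\frac{121}x=242b-10 .
\]

The only other possibility is $n\lambda=\frac16$. Then $\bar f=0$, $q=6$, and $v$ contributes 9. The axial slopes are $j/6$ and $j'/6$, with $1\le j\le j'\le6$ and $j+j'=nd'$ for an integer $d'\le6$. On the first axial ray, $A=i/6$ requires $0<N<in$ and $N\equiv in\bmod j$. This ray contributes at most
\[
\sum_i\nu_6(i)\left(\lceil in/j\rceil-1\right)<30n/j,
\]
and the sum equals $30n-9$ when $j=1$. The non-axial rays contribute at most $10d'$. If $d'=1$ they form one orbit of type $II$ and contribute exactly 1. Since $30n/j+30n/j'=30(j+j')^2/(d'jj')$, we find $M\le198$ unless $d'=1$ and $(j,j')$ is $(1,5)$ or $(1,6)$. For $(1,5)$ we have $\lambda=\frac1{36}$ and $M\le212<242b-10$. For $(1,6)$ we have
\[
\lambda=\tfrac1{42},\qquad M\le9+201+30+1=241.
\]
We call this last kind of fiber \emph{special}. Its limiting K3 surface $y^2=x^3+z^7-1$ has an automorphism that acts on the two-form with order 42. The transcendental lattice therefore has rank 12. By specialization, a special fiber forces the geometric Picard number of $Y$ to be at most 10.

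\subsection{Branches}

For the other types we need two estimates for the branches that leave $I$. In both, $N$ is fixed, $\theta>0$, and $v\in I\cap T_N$.

\paragraph{Branches with $\kappa(v)=0$.}
Assume that $12\theta$ is an integer between 2 and 10. Consider a set of directions leaving $I$ at $v$, with at most 10 roots of $\Delta$ in each and at most 12 in all. If $v$ is not $N$-integral, take only one direction. We show that
\begin{equation}
\text{these directions contribute at most }24\theta-2.
\label{eq:branch0}
\end{equation}
For an $N$-integral disc with $A\le1$, put $\delta=12(1-A)+N\kappa(u)$. This is a non-negative integer, and $\nu\le\max(1,\delta)$ by \eqref{eq:nu}. Call the next $N$-integral discs outward with $A\le1$ the children of $u$. By \eqref{eq:slopes}, a child in a direction with $e_i$ roots has $\delta_i\le\delta-12+e_i\le\delta-2$.

We claim that a disc with $\delta\le10$ and its descendants contribute at most $\max(1,2\delta)$. We use induction on $\delta$. If there is one child, the descendants contribute at most $\max(1,2\delta-4)$. If there are several, they contribute at most
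\[
\sum_i(2\delta_i+1)\le2\sum_ie_i+4\delta-46.
\]
This is at most $2\delta-4$ because $\sum e_i\le10$. A disc with a child has $\nu\le\min(4,\delta)$, so the claim follows.

If $v$ is $N$-integral, the same estimates with $\delta=12\theta$ and $\sum e_i\le12$ give \eqref{eq:branch0}. Otherwise the first $N$-integral disc has $\delta\le12\theta-1$, and \eqref{eq:branch0} follows from the claim.

The hypothesis on the roots holds at an endpoint with $\kappa(v)=0$ when $\ell>0$. Indeed, removing the $(4,6)$ point from $(\bar f,\bar g)$ leaves a rational elliptic surface. Its Euler number is 12 and its fibers have $e\le10$.

\paragraph{Branches with $\kappa(v)>0$.}
A direction leaving $I$ now has slope $s=\frac12$ or $1$. If it contains $e$ roots, we show that it contributes at most
\begin{equation}
c+sN\kappa(v)+e\theta,\qquad c=1\text{ if }\theta\le\tfrac12,\quad c=5\text{ otherwise}.
\label{eq:branch1}
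\end{equation}
Let $u$ be the first $N$-integral disc in this direction, at distance $y/N$. Both $f$ and $g$ attain $\psi$ on the initial edge, so $A_0=N\lambda+sy$ lies in $\frac12\ZZ$. By convexity $A(u)\ge A_0$, and each further step raises $A$ by at least $\frac12$. At most one forward direction can have slope $\frac12$, since the backward one has $w\ge\frac32$. So there is at most one disc with $A<1$. It requires $\theta>\frac12$ and contributes at most 4. There is also at most one disc $u'$ with $A=1$.

If the slope is constant from $v$ to $u'$, then $N\kappa(u')\le N\kappa(v)+e\theta/s$ and $\nu\le1+sN\kappa(u')$. This gives \eqref{eq:branch1}. Otherwise $u'=u$, $A_0=s=\frac12$ and $y=2\theta-1$. As long as the function $\kappa$ stays positive, the quartic $h$ has a triple root backward and a single root forward. The forward root is Galois invariant, so it points along $T_N$ and the slope stays $\frac12$. Since the slope does change, $\kappa$ must vanish somewhere between $v$ and $u$. Hence $N\kappa(u)\le ey\le e\theta$, which again gives \eqref{eq:branch1}.

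\subsection{Fibers of types (b), (c) and (d)}
\label{sec:bcd}

We use twice the fact that, by concavity, the sum of $\kappa(u)$ over the $N$-integral discs of $I$ is at most $N\cA+\kappa$.

If $\lambda=1$, only the 1-integral discs of $I$ contribute, each at most $\max(1,\kappa(u))$. This gives both bounds in Table \ref{t:local}. It also shows that a marked fiber with $\lambda=1$ has $\ell\ge1$ or $\kappa\ge2$. Assume from now on that $\lambda<1$.

\paragraph{Type (b).}
Write $I=\{v\}$ with $v=D(0,r)$, and let $n$ be the denominator of $r$. The quartic $h$ has distinct roots, and its monomials $z^{2-j}$ satisfy $2\lambda-jr\in\ZZ$. Hence $n\le4$, and $4\lambda$ or $6\lambda$ is an integer.

Let $\theta>0$. If $v$ is $N$-integral, then $\theta=\frac12$, and we count $v$ and the four directions of slope $\frac12$. Otherwise we count two directions. In both cases \eqref{eq:branch1} gives at most $2N\kappa+24\theta+10$. The value $N=1/\lambda$ adds at most $1+N\kappa/2$. Summing over $N$ gives the entries of Table \ref{t:local} with $\lambda\ge\frac14$.

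For $\lambda=\frac16$ we have $n=3$, and we can take $h=z(z^3-c)$. The terms $e\theta$ add up to at most 60. The other contributions are bounded as follows.
\begin{itemize}
\item The disc $v$ gives $5+3\kappa$, from $N=3,6$.
\item The direction $z=0$ gives $13+\frac{15}2\kappa$, from $N=1,\dots,5$.
\item The orbit of the other three roots gives $1+\frac32\kappa$, from $N=3$.
\item The direction $z=\infty$ has slope 1, $q=2$ and $A\in\frac N2+\ZZ$. It gives $6+3\kappa$, from $N=1,2,4$.
\end{itemize}
The total is $15\kappa+85$.

\paragraph{Type (c).}
Directions leaving the interior of $I$ have slope 1. So if $I\subset T_N$, the contributing discs off $I$ lie beyond its two endpoints. If $I$ is flipped and $N$ is odd, they lie in two directions at the midpoint, and these contain no roots. In both cases \eqref{eq:branch0} bounds their contribution by $2(24\theta-2)$.

For $\lambda>\frac12$ the segment itself contributes at most $3(\ell+1)$. For $\lambda=1/q$ an unflipped segment contributes at most $\sum_N(N\ell+1)\nu_q(N)$. Therefore
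\[
M\le h_q\ell+\sum_i\nu_q(i)+20(q-1),
\]
as in the table. A flipped segment contributes only for even $N$. It has at most $N\ell/2+1$ orbits, with $\nu\le4$, and with $\nu\le1$ if $N=q$. This gives no more than the unflipped bound. For $\lambda=\frac16$ it gives $M\le15\ell+109$.

We need one refinement for unflipped fibers with $\lambda=\frac16$. Suppose a $II^*$ root $\sigma$ lies beyond the endpoint $v$. Then $\bar g$ has roots of multiplicities $6,5,1$. These give three invariant directions, so $v$ is 1-integral. The direction of $\sigma$ contains no other root of $g$, so the slope stays $\frac16$ all the way to $\sigma$. This direction contributes $\sum_i(i-1)\nu_6(i)=21$. The simple root contributes at most one disc, with $\delta=0$. The end thus contributes at most 22 instead of 50. The constant 109 becomes 81 if there is one $II^*$ root, and 53 if there are two.

\paragraph{Type (d).}
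Here $\lambda=\frac12$. If $I$ is unflipped, it has $q=2$. It contributes at most $4(\ell+1)$ for $N=1$, and at most $2\ell+1+2\cA+\kappa$ for $N=2$. An end with $\kappa(v)=0$ adds at most 10. An end with $\kappa(v)>0$ and $e$ roots beyond it adds at most $2+\kappa+e/2$, by \eqref{eq:branch1}. The total is at most $2\cA+6\ell+3\kappa+29$.

If $I$ is flipped, the orbits with $N=2$ contribute at most $\ell+1+2\cA+2\kappa$. The two directions of $T_1$ at the midpoint add at most $2\kappa+14$. This completes Table \ref{t:local}.

\section{Bounds}
\label{sec:bounds}

\subsection{Lengths of the segments}

We work on a finite cover of $\PP^1$ on which all the roots in question are sections and all the discs in question are integral. Degrees and intersection numbers are divided by the degree of the cover.

A choice of $v_p\in I_p$ at every point defines a ruled surface. If a section $\sigma$ is placed at $z=\infty$, its self-intersection on this surface is $\sigma^2=\sum_pr(v_p)$. Let $n(\sigma)$ be the value of $-\sigma^2$ when each $v_p$ is the point of $I_p$ nearest to $\sigma$. Moving the $v_p$ away from these points increases $\sigma^2$ by the total distance moved.

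Expand $f=\sum f_j(z-c)^{4-j}$ and $g=\sum g_j(z-c)^{6-j}$. Then \eqref{eq:conditions} says that
\begin{equation}
\ord f_j\ge4b+jr,\qquad\ord g_j\ge6b+jr.
\label{eq:coefficients}
\end{equation}
The coefficients of the highest powers of $z$ do not depend on $c$. They are rational sections of $\mathcal O(8)$ and $\mathcal O(12)$. Summing their orders over $p$ gives
\begin{equation}
n(\sigma)\le m/s(\sigma).
\label{eq:n}
\end{equation}

On a ruled surface with fiber $F$, the relative anticanonical class is $2\sigma-\sigma^2F$ for every section $\sigma$. The class of $\Delta$ is 12 times this class plus $24F$. Comparing the vertical part of $\Delta$ with \eqref{eq:conditions} gives
\begin{equation}
\sum_p\kappa(v_p)\le12m-\tfrac12\sum_\sigma e(\sigma)\,\sigma^2.
\label{eq:disc}
\end{equation}
Add this inequality for two opposite choices of endpoints. The result is
\begin{equation}
\sum_p\hat\ell_p\le2m+\frac1{12}\sum_\sigma e(\sigma)n(\sigma)\le\Big(2+\sum_\sigma\frac{e(\sigma)}{12s(\sigma)}\Big)m .
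\label{eq:length}
\end{equation}
In particular $m\ge0$. The ratio $e/s$ is $60,36,24$ for $II^*,III^*,IV^*$. It is at most $2e$ for the other additive types, and it equals $e$ for $I_k$. So the last bracket is at most the number $L$ in Table \ref{t:global}. We define
\[
\tau_p=\hat\ell_p/L,\qquad\text{so that}\qquad\sum_p\tau_p\le m .
\]

\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|c|c|c|}
\hline
$E$-roots & $L$ & $(c,c')$ & Allowance $Q$\\
\hline
none & $4+E/12$ & & $6\ell+4\kappa+104\tau$\\
one $IV^*$ & $20/3$ & $(3,12)$ & $208\tau$\\
one $III^*$ & $15/2$ & $(2,12)$ & $208\tau$\\
one $II^*$ & $28/3$ & $(1,12)$ & $208\tau$\\
several $IV^*$ & $8$ & $(3,3)$ & $208\tau$\\
$III^*$ with $III^*$ or $IV^*$ & $9$ & $(2,3)$ & $208\tau$\\
$II^*$ with $III^*$ or $IV^*$ & $65/6$ & $(1,3)$ & $226\tau$\\
two $II^*$ & $12$ & $(1,1)$ & $232\tau$\\
\hline
\end{tabular}
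\caption{\footnotesize Constants for each configuration of $E$-roots. In the first row $E\le24$ is the sum of $e$ over the additive roots. The allowances are used in Section \ref{sec:moduli}.}
\label{t:global}
\end{table}

We next show that every marked fiber satisfies
\begin{equation}
\cA\le54\tau^2.
\label{eq:area}
\end{equation}
Additive roots are common roots of $f$ and $g$, so they lie beyond the endpoints of $I$.

Suppose there is no $E$-root. By \eqref{eq:slopes}, the slope of $\kappa(u)$ drops by at most $24-E$ in the interior of $I$. Hence
\[
\cA\le6\ell(\hat\ell-\ell)+\frac{24-E}8\ell^2\le\frac{72\hat\ell^2}{24+E}=\frac{(48+E)^2}{2(24+E)}\tau^2\le54\tau^2.
\]

Suppose instead that an $E$-root lies beyond an endpoint. That direction has $\frac12<w<1$, so the function $\kappa$ vanishes at the endpoint. In particular type (b) does not occur. If $\ell>0$ and the inward slope of $\kappa(u)$ is $k$, the rational elliptic surface at this end has an $I_k$ fiber. The Shioda-Tate formula then gives $k\le11-e$. Two $E$-roots must lie at opposite ends, since this surface has Euler number 12.

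The graph of $\kappa(u)$ therefore lies under a triangle with base $\hat\ell$ and the slopes $c,c'$ of Table \ref{t:global}. Its height is $L\tau cc'/(c+c')$. Substituting the values in each row gives \eqref{eq:area}, and also $6\ell+4\kappa\le104\tau$. So in every row
\begin{equation}
Q\ge6\ell+4\kappa+104\tau,\qquad\text{and}\qquad 4\le L\le12.
\label{eq:Q}
\end{equation}

When there is no $E$-root we also have
\begin{equation}
\kt\le19m.
\label{eq:kappa}
\end{equation}
To see this, apply \eqref{eq:disc} at the maxima of $\kappa(u)$. If no root has negative square, then $\kt\le12m$. If a root has $\sigma^2=-d<0$, all the other roots have square at least $d$, so $\kt\le12m+(e(\sigma)-12)d$. By \eqref{eq:switch}, $e(\sigma)>12$ is possible only for type $I_k$. Then $e\le19$, and $d\le m$ by \eqref{eq:n}.

\subsection{Loss of moduli}
\label{sec:moduli}

Long segments reduce the number of moduli. The precise statement, which we now prove, is
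\begin{equation}
D+\sum_pQ_p\le242m.
\label{eq:budget}
\end{equation}

Let $R$ be the bundle of pairs $(\dot f,\dot g)$ that satisfy the first two conditions of \eqref{eq:conditions} on every $I_p$. Let $\mathfrak g$ be the bundle of vector fields $\xi(z)\partial_z\in\mathfrak{sl}_2$ with $u(\xi)\ge r$ on every $I_p$. Acting on $(f,g)$ embeds $\mathfrak g$ in $R$. Near each $p$, a family of coordinate changes holds $I_p$ fixed as $X$ varies. So the pullback of $\cN$ is a subsheaf of $R/\mathfrak g$ modulo torsion.

Let $\sigma$ be a section that lies beyond an endpoint of every $I_p$. Put $\beta=n(\sigma)$ and $\alpha=\lt-\beta$, and filter $R$ by the order of vanishing at $\sigma$. By \eqref{eq:coefficients}, the pieces $\dot g_j$ and $\dot g_{-j}$, for $j\ge0$, have degrees $6m-j\alpha$ and $6m-j\beta$. The same holds for $\dot f$ with $4m$ in place of $6m$. The pieces of $\mathfrak g$ have degrees $-\beta,0,-\alpha$. The degree of a subsheaf is at most the sum of the positive degrees of the pieces. Hence
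\begin{equation}
D\le10m+\lt+\Phi(\alpha)+\Phi(\beta),\qquad\Phi(x)=\sum_{j=1}^6(6m-jx)_++\sum_{j=1}^4(4m-jx)_+ .
\label{eq:D}
\end{equation}
The right side is convex in $(\lt,\beta)$.

For a general constant $\gamma$, the roots of $f^3+\gamma g^2$ lie beyond the endpoints of every $I_p$. The proof of \eqref{eq:length} applies to this form, with $\kappa$ replaced by zero. So one of its roots has
\begin{equation}
\tfrac12\lt-m\le\beta\le m/s(\sigma).
\label{eq:beta}
\end{equation}

\paragraph{No $E$-root.}
By \eqref{eq:beta}, the point $(\lt,\beta)$ lies in the triangle with vertices $(0,-m)$, $(0,2m)$, $(6m,2m)$. At these vertices, the terms of \eqref{eq:D} that come from $\dot f$ and $\mathfrak g$ add up to $36m,42m,12m$. These terms are therefore at most $42m-5\lt$.

For $\dot g$ we use the third condition in \eqref{eq:conditions}, at points $v_p$ where $\kappa(u)$ is maximal. Impose it on $\dot\Delta=12f^2\dot f+54g\dot g$. The resulting subsheaf of $R$ still contains $\mathfrak g$, and its image still contains $\cN$. Its elements with $\dot f=0$ satisfy $v_p(\dot g)\ge6(r+b)+\kappa_p$.

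The ruled surface defined by the $v_p$ has a section with $|\sigma^2|\le2m$. This follows from \eqref{eq:n} and from \eqref{eq:disc} for $f^3+\gamma g^2$. So $\dot g$ contributes at most $\sum_{|j|\le6}(6m-\kt+2jm)_+$. This function of $\kt$ is convex, equals $90m$ at 0, and vanishes at $19m$. Thus
\begin{equation}
D\le132m-5\lt-\tfrac{90}{19}\kt.
\label{eq:noE}
\end{equation}
Since $\lt\le6m$, this gives \eqref{eq:budget}. By \eqref{eq:kappa}, it also gives \eqref{eq:budget} with the alternative allowance
\begin{equation}
Q=5\ell+\tfrac{21}2\kappa.
\label{eq:Qalt}
\end{equation}

\paragraph{$E$-roots, but no $II^*$.}
Now $\beta\le4m$ and $\lt\le9m$. Evaluate \eqref{eq:D} at the two extreme values of $\beta$. This gives $D\le188m,\ 32m,\ \frac{45}2m$ for $\lt=0,\ \frac{16}3m,\ 9m$ respectively. With one $E$-root we have $\hat\ell\le(1+c/12)\ell$, and with several we have $\hat\ell=\ell$. In each case $\sum\tau_p\le\min(m,\frac3{16}\lt)$. Convexity gives \eqref{eq:budget}.

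\paragraph{One $II^*$ root.}
Take $\sigma$ to be this root. Then $f_j=0$ for $j<0$, and $g_j=0$ for $j<-1$. We claim that $\ord g_{-1}=6b-r$ at the point of each $I_p$ nearest to $\sigma$. At a marked point this holds because the slope toward $\sigma$ is positive. At an unmarked point, a higher order would give $a\le1$ on the next 1-integral disc toward $\sigma$, and hence a second component. Summing over $p$ gives $\beta=6m$.

The three pieces of $\mathfrak g$ now inject into the pieces $\dot g_{-2},\dot g_{-1},\dot g_0$. The cokernels are torsion, of lengths $0,0,\lt$. Hence
\[
D\le4m+\lt+\Phi(\lt-6m).
\]
The right side equals $242m,\ 20m,\ 16m$ for $\lt=0,\ 8m,\ \frac{65}6m$. If $\sigma$ is the only $E$-root, then $\sum\tau_p\le\min(m,\frac18\lt)$. Otherwise $\sum\tau_p=\frac6{65}\lt$. In both cases convexity gives \eqref{eq:budget}.

\paragraph{Two $II^*$ roots.}
Placing the roots at $z=0,\infty$ gives
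\begin{equation}
y^2=x^3+f_0z^4x+g_{-1}z^7+g_0z^6+g_1z^5 .
\label{eq:E8E8}
\end{equation}
By the preceding argument, $\ord(g_1g_{-1})=12b+\ell$ at every point. So $\lt=12m$. The invariants $f_0,g_0,g_1g_{-1}$ determine the model up to a change of $z$. Their variations embed $\cN$ in a sum of line bundles of degrees at most $4m,6m,0$. So $D\le10m$, which completes the proof of \eqref{eq:budget}.

\subsection{The sum of the Hodge numbers}

Define the \emph{surplus} of a marked fiber by
\[
S=242b+Q-M.
\]
Since $m+\sum b_p=2$, the inequalities \eqref{eq:sum} and \eqref{eq:budget} give
\begin{equation}
h_{11}+h_{21}\le502-\sum_pS_p .
\label{eq:surplus}
\end{equation}
We now estimate $S$ from Table \ref{t:local}, using $\tau\le m\le1+\lambda$. A special fiber has $S\ge-\frac{100}{21}>-5$. Every other fiber of type (a) has $S\ge10$.

Suppose first that there is a fiber of type (b) with $\lambda\le\frac14$. Then there is no $E$-root, and we use the allowance \eqref{eq:Qalt}. By \eqref{eq:kappa}, such a fiber has $S\ge31$ if $\lambda=\frac14$, and $S\ge16$ if $\lambda=\frac16$. Any other fiber has $\tau\le\frac54-b$ and $\ell\le6\tau$. If it is not special, its surplus is non-negative, for the following reasons.
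\begin{itemize}
\item For $\lambda=1$, we have $M\le\frac{17}2\kappa$ if $\kappa\ge1$, and $M\le2\ell$ otherwise.
\item For type (b) with $\frac13\le\lambda<1$, and type (c) with $\frac12<\lambda<1$, it is immediate from the table.
\item For type (c) with $\lambda=\frac12,\frac13,\frac14,\frac16$, we have $M-Q\le30,72,107,172$.
\item For type (d) with $\lambda=\frac12$, \eqref{eq:area} gives $M-Q\le95$.
\end{itemize}
There is room for at most one special fiber, so $\sum S_p>0$.

Now suppose there is no such fiber, and use the allowances of Table \ref{t:global}. By \eqref{eq:area} and \eqref{eq:Q}, the fibers of types (b), (c), (d) have $S\ge5$, with the one exception described in the last item.
\begin{itemize}
\item For $\lambda=1$, we have $S\ge5\ell+3\kappa-1+\tau(104-54\tau)$. If $\tau\le1$, this is at least $9\ell+3\kappa-1\ge5$, because $\ell\ge1$ or $\kappa\ge2$. If $1<\tau\le2$, it is at least $5\hat\ell-9\ge11$.
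\item For type (d) with $\lambda=\frac12$, we have $S\ge92+104\tau-108\tau^2\ge5$, because $\tau\le\frac32$.
\item For type (b) with $\lambda=\frac13$, \eqref{eq:kappa} gives $S\ge27$. The cases $\frac12\le\lambda<1$ are immediate.
\item For type (c) we have $Q\ge14\ell$. This settles $\frac13\le\lambda<1$. For $\lambda=\frac14$ we have $\ell\le15$, so $S\ge53$.
\item For type (c) with $\lambda=\frac16$, we have $\tau\le\frac76$ and $242b=\frac{605}3$. In the first six rows of Table \ref{t:global}, $M-Q\le72\tau+109$, so $S\ge8$. In the seventh row the segment is unflipped, because the $II^*$ root is unique. There $M-Q\le99\tau+81$, so $S\ge\frac{31}6$. In the last row a flipped segment has $M-Q\le109$. An unflipped one has $M\le30\ell+53$, and so
\begin{equation}
S\ge\tfrac{446}3-128\tau\ge-\tfrac23 .
\label{eq:long}
\end{equation}
This is more than 5 if $\tau\le1$. If $\tau>1$ we call the fiber \emph{long}.
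\end{itemize}

There is at most one long fiber. It cannot occur together with a special fiber, since two $II^*$ roots give geometric Picard number at least 18.

If there are two special fibers, then $m\le\frac1{21}$ and there is no other marked fiber. Indeed, another one would need $b\ge\frac1{14}$, or $\ell\ge1$, or $\kappa\ge2$. But $b\le\frac1{21}$, $\ell\le12m$ and $\kappa\le26m$.

Therefore $\sum S_p>0$, and $h_{11}+h_{21}<502$, except in two situations. Either the marked fibers consist of $k=0,1$ or $2$ special fibers, or there is a single marked fiber and it is long.

\subsection{The three peaks}

Suppose first that the marked fibers are $k$ special fibers and that there is a $II^*$ root. This root is unique, since $\lt=0<12m$. Rescale $z$ and translate it by the mean of the finite roots of $g$. The model becomes
\[
y^2=x^3+x\sum_{j=0}^4t_{4+6j}z^{4-j}+z^7+\sum_{j=1}^6t_{6+6j}z^{6-j},\qquad t_w\in H^0(\PP^1,\mathcal O(2w)).
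\]
The eleven weights $w$ add up to 242. By \eqref{eq:coefficients}, each $t_w$ vanishes to order at least $\lceil41w/42\rceil$ at a special fiber. These orders add up to 241. Allowing for the positions of the special fibers, we get
\[
h_{21}\le495-241k+k-4=491-240k,\qquad h_{11}\le1+\rho+240k.
\]
The $II^*$ root gives $\rho\ge10$. If $\rho=10$, the sum is at most 502, with equality only for the pairs \eqref{eq:peaks}. If $\rho>10$, then $k=0$, and $\cN$ is a subsheaf of $\bigoplus\mathcal O(2w)$ of rank at most ten. Then $D<484$ and the sum is below 502.

Suppose next that there is no $II^*$ root. Then $D\le188m$, and for $k\le1$ the sum is at most 451. For $k=2$ we have $h_{11}\le11+480$, and we bound $h_{21}$ directly. Each special disc lies at distance $\frac17$ from a 1-integral disc. These two integral discs and the unmarked ones define a surface $\FF_d$. Each special disc is centered at a point of this surface, and there are two disjoint sections whose union contains both points. The two sections have
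\[
n(\sigma)=\pm\left(d\pm\tfrac17\pm\tfrac17\right).
\]
By \eqref{eq:n}, both values are at most $4m=\frac4{21}$. So $d=0$, and the points lie on different sections. Place them at $(t,z)=(0,0)$ and $(\infty,\infty)$. Then \eqref{eq:coefficients} allows only $t^4z^4$ in $f$. In $g$ it allows only the five monomials $t^iz^{6-j}$ with $41\le7i-j\le43$. Hence $h_{21}\le6$, and the sum is at most 497.

Finally suppose that there is a long fiber. By results of Inose and Shioda \cite{Shioda}, the surface \eqref{eq:E8E8} has geometric Picard number $18+\operatorname{rank}\operatorname{Hom}(E_1,E_2)$. Here $E_1,E_2$ are the elliptic curves whose invariants $J_i=j(E_i)/1728$ satisfy
\[
J_1J_2=-\frac{f_0^3}{27g_1g_{-1}},\qquad(1-J_1)(1-J_2)=\frac{g_0^2}{4g_1g_{-1}} .
\]
At the long fiber $\ord f_0\ge4$, $\ord g_0=5$ and $\ord(g_1g_{-1})=10+\ell$. So exactly one of $J_1,J_2$ has a pole there. The two curves are therefore not isogenous, and $\rho\le18$.

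If the long fiber is the only marked fiber, then $m=\frac76$ and $\ell=14$. So $M\le473$ and $h_{11}\le491$. The three invariants of \eqref{eq:E8E8} have $5+8+1$ coefficients, so $h_{21}\le14+1-4=11$. The sum is at most 502, with equality only for $(491,11)$.

This proves the first inequality in \eqref{eq:main}, together with its equality cases.

\subsection{The individual Hodge numbers}

If $h_{11}\ge11$, the bound on the sum gives $h_{21}\le491$. If $h_{11}\le10$, then $2\le\rho\le9$ and $\mu\le7$. There is then no $II^*$ root, so $D\le188m\le376$, and \eqref{eq:sum} gives $h_{21}\le398$. In both cases the Euler number satisfies $\chi=2(h_{11}-h_{21})\ge-960$.

For $h_{11}$, note that all our allowances satisfy $\sum Q_p\le232m$. So \eqref{eq:h11} gives
\[
h_{11}\le485+\rho-10m-\sum_p(S_p+1).
\]
If there is a fiber of type (b) with $\lambda\le\frac14$, this is at most 489. Here we use $\rho\le10$ when a special fiber is also present. If there is a long fiber, then $\rho\le18$, $m\ge\tau$ and \eqref{eq:long} give
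\[
h_{11}\le\tfrac{1060}3+118\tau\le491.
\]

In all other cases, each non-special fiber has $S+1\ge7b$. This is because $S\ge10$ for type (a), while $S\ge5$ and $b\le\frac56$ for the other types. With no special fiber we get $h_{11}\le505-14=491$. With one we get $h_{11}\le251+235\cdot\frac{43}{42}<492$. With two there is no other marked fiber, and $h_{11}\le491$. This completes the proof of \eqref{eq:main}.

\section{Extensions}
\label{sec:extensions}

\subsection{The rest of the shield}

The line $h_{11}+h_{21}=502$ touches the region of known Hodge numbers only at its three peaks. We have not determined the boundary between them. Several entries of Table \ref{t:local} are far from optimal, and a finer bound would require improving them. The inequality $\chi\le960$ is also not established here, since it needs a lower bound on $h_{21}$ when $h_{11}>480$. Nor do our estimates give the sharp bound $h^{1,1}(B)\le194$ that was obtained from physical assumptions in \cite{KVX}.

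\subsection{Threefolds without a section}

The rational section is used throughout, in the form of the Weierstrass model. Formula \eqref{eq:h11} and the invariants $b_p$ have analogues for any K3-fibered Calabi-Yau threefold. It is therefore natural to ask whether \eqref{eq:main} holds for all of these, and for genus one fibrations without a section. Both questions remain open, as does the suggestion of \cite{JT} for threefolds with no fibration.

\begin{thebibliography}{99}

\bibitem{KS} M.~Kreuzer and H.~Skarke, ``Complete classification of reflexive polyhedra in four dimensions,'' hep-th/0002240.

\bibitem{CCS} P.~Candelas, A.~Constantin and H.~Skarke, ``An abundance of K3 fibrations from polyhedra with interchangeable parts,'' arXiv:1207.4792.

\bibitem{Gross} M.~Gross, ``A finiteness theorem for elliptic Calabi-Yau threefolds,'' Duke Math.\ J.\ {\bf 74} (1994) 271.

\bibitem{FHS} S.~Filipazzi, C.~Hacon and R.~Svaldi, ``Boundedness of elliptic Calabi-Yau threefolds,'' arXiv:2112.01352.

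\bibitem{Taylor} W.~Taylor, ``On the Hodge structure of elliptically fibered Calabi-Yau threefolds,'' arXiv:1205.0952.

\bibitem{JT} S.~B.~Johnson and W.~Taylor, ``Calabi-Yau threefolds with large $h^{2,1}$,'' arXiv:1406.0514.

\bibitem{KVX} H.-C.~Kim, C.~Vafa and K.~Xu, ``Finite landscape of 6d $\mathcal N=(1,0)$ supergravity,'' arXiv:2411.19155.

\bibitem{BL} C.~Birkar and S.-J.~Lee, ``A Picard rank bound for base surfaces of elliptic Calabi-Yau 3-folds,'' arXiv:2507.06317.

\bibitem{Lee} S.-J.~Lee, ``Explicit bounds in elliptic Calabi-Yau threefolds: dialogues between physics and geometry,'' arXiv:2611.37923.

\bibitem{ABE} V.~Alexeev, A.~Brunyate and P.~Engel, ``Compactifications of moduli of elliptic K3 surfaces: stable pair and toroidal,'' arXiv:2002.07127.

\bibitem{Odaka} Y.~Odaka, ``PL density invariant for type II degenerating K3 surfaces, moduli compactification and hyperK\"ahler metrics,'' arXiv:2010.00416.

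\bibitem{LW} S.-J.~Lee and T.~Weigand, ``Elliptic K3 surfaces at infinite complex structure and their refined Kulikov models,'' arXiv:2112.07682.

\bibitem{Kollar-def} J.~Koll\'ar, ``Deformations of elliptic Calabi-Yau manifolds,'' arXiv:1206.5721.

\bibitem{Kollar-flops} J.~Koll\'ar, ``Flops,'' Nagoya Math.\ J.\ {\bf 113} (1989) 15.

\bibitem{GMPSW} A.~Grassi, R.~Miranda, K.~Paranjape, V.~Srinivas and T.~Weigand, ``Bounds on the Mordell-Weil rank of elliptic fibrations,'' arXiv:2603.24666.

\bibitem{SS} M.~Sch\"utt and T.~Shioda, ``Elliptic surfaces,'' arXiv:0907.0298.

\bibitem{AM} P.~S.~Aspinwall and D.~R.~Morrison, ``Point-like instantons on K3 orbifolds,'' hep-th/9705104.

\bibitem{Tate} M.~Bershadsky, K.~Intriligator, S.~Kachru, D.~R.~Morrison, V.~Sadov and C.~Vafa, ``Geometric singularities and enhanced gauge symmetries,'' hep-th/9605200.

\bibitem{KM} J.~Koll\'ar and S.~Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press (1998), Theorem 5.50.

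\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan, ``Existence of minimal models for varieties of log general type,'' J.\ Amer.\ Math.\ Soc.\ {\bf 23} (2010) 405, Corollary 1.4.3.

\bibitem{Shioda} T.~Shioda, ``Correspondence of elliptic curves and Mordell-Weil lattices of certain elliptic K3 surfaces,'' in \emph{Algebraic Cycles and Motives}, vol.~2, Cambridge University Press (2007).

\end{thebibliography}

\end{document}
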